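\documentclass[11pt,twoside]{article}

\usepackage{amsfonts,amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\par\smallskip\noindent{\it #1.} }{\hfill$\Box$\par\medskip}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Gr{{\mathbf G}}
\def\FF{\widehat}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{\delta}
\def\o{\omega}
\def\supp{\mathsf{supp}}

\title{Explicit uncertainty in cyclic groups\\ and the sparse Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it \small
We construct an explicit set of $k\exp(O((\log\log N)^4))$ frequencies in $\Z/N\Z$ from which any function concentrated on $k$ points can be stably recovered, by a deterministic algorithm with the same bound on its running time. This breaks the quadratic barrier for deterministic sparse Fourier transforms in cyclic groups.
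}

\section{Introduction}

Let $\Gr=\Z/N\Z$ and $e(t)=e^{2\pi i t}$. The Fourier transform of $f:\Gr\to\C$ is
\[
\FF f(\xi)=\sum_{x\in\Gr}f(x)e(-\xi x/N)\,.
\]
The classical inequality $|\supp f|\cdot|\supp\FF f|\ge N$, valid for $f\neq0$ (see \cite{DS}), ignores the position of the frequencies. Much more is true when they are well chosen. By \cite{CT}, \cite{RV}, a random set $\Omega$ of size $k\log^{O(1)}N$ typically has the following property: no function concentrated on $k$ points has a small Fourier transform on $\Omega$, and every such function can be stably recovered from $\FF f|_\Omega$. After exchanging $f$ and $\FF f$, fast recovery is the problem of the {\it sparse Fourier transform}. Randomized algorithms solve it in time $k\log^{O(1)}N$, see \cite{HIKP}.

Without randomness one meets the well-known {\it quadratic barrier}. The deterministic algorithms of \cite{Iwen}, \cite{MZIC}, \cite{LN} use $k^2\log^{O(1)}N$ samples and at least as much time, and so give nothing for $k\ge\sqrt N$. The explicit matrices of \cite{BDFKK} and \cite{BGIKS} pass the barrier, but their rows are not characters of $\Gr$. Cheraghchi and Indyk \cite{CI} passed it for the group $\mathbb F_2^n$, obtaining time $k^{1+\alpha}n^{O(1)}$ for any fixed $\alpha>0$. Their method rests on linear maps between vector spaces, whereas a group of prime order has no nontrivial proper quotients. To the best of our knowledge, for cyclic groups it has remained open whether the exponent $2$ can be lowered at all, either for an explicit set $\Omega$ or for a stable deterministic algorithm.

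We show that in both problems $k\cdot N^{o(1)}$ is enough. Put
\[
\mathcal E=\exp\big(C(\log\log N)^4\big)\,,
\]
where $C$ is a suitable absolute constant.

\begin{theorem}\label{t:main}
Let $N$ be sufficiently large and $1\le k\le N$. One can construct deterministically, in at most $k\mathcal E$ operations, a set $\Omega\subseteq\Gr$ with $|\Omega|\le k\mathcal E$ such that for all $f:\Gr\to\C$ and all $X\subseteq\Gr$, $|X|\le k$, one has
\begin{equation}\label{f:main}
\sum_{x\in X}|f(x)|\le\frac{\|f\|_1}{\log N}+\mathcal E\sqrt k\,\max_{\xi\in\Omega}|\FF f(\xi)|\,.
\end{equation}
\end{theorem}

Call a function {\it $k$-sparse} if its support has at most $k$ elements, and let $\sigma_k(f)$ be the $\ell_1$-distance from $f$ to the $k$-sparse functions.

\begin{theorem}\label{t:alg}
For the same set $\Omega$ there is a deterministic algorithm with the following property. Given the values $\FF f(\xi)$, $\xi\in\Omega$, each with an error of at most $\eta$, it makes at most $k\mathcal E$ operations and returns a $k$-sparse function $f_*$ with
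\begin{equation}\label{f:alg}
\|f-f_*\|_1\le14\,\sigma_k(f)+\mathcal E\sqrt k\,\eta+N^{-100}\|f\|_1\,.
\end{equation}
\end{theorem}

Thus the number of samples and the running time are $k^{1+o(1)}$ as soon as $k\ge\exp((\log\log N)^5)$, and no arithmetic condition on $N$ is required. Both theorems are optimal up to the factor $\mathcal E$ (see Remark \ref{r:tight}). We do not obtain a polylogarithmic $\mathcal E$, so for very small $k$ the quadratic bounds remain better. Nor do we claim the two-sided $\ell_2$ estimate (the restricted isometry property) that random sets satisfy.

Part of our argument resembles Shkredov's uncertainty principle for convolutions \cite{Sh}, which sets the popular differences of a set against large Fourier coefficients. In its proof the Katz--Koester inclusion \cite{KK} transfers popular differences from a set to a sumset, and Parseval's identity is applied to the sumset while the latter is still sparse. We use the same two tools to {\it exclude} popular differences. Collisions under a dilation of the circle by a prime $q$ are differences lying in the subgroup of order $q$. We transfer them to a larger sumset that does not depend on $q$, and there Parseval's identity shows that they are rare on average over $q$.

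Several other ideas are borrowed. The primes are chosen by a Nisan--Wigderson design \cite{NW}, \cite{RRV}, and Lemma \ref{l:NW} follows the reconstruction arguments of \cite{Tr}, \cite{TUZ}. Averaging over prime dilations of the circle appears in \cite{AP}. The passage from almost injective hashing to recovery is modelled on \cite{BGIKS}, \cite{CI}, and Gaussian windows and location by phases are standard, see \cite{HIKP}. The new ingredient is Theorem \ref{t:hash}. All proofs are given in full.

\section{Definitions and notation}

Throughout, $N$ is large, $L=\log N$ and $\ell=\log L$, with natural logarithms. All implied constants are absolute. The symbols $\E$ and $\P$ refer to the uniform choice from a finite set or multiset, unless another distribution is specified. An {\it operation} is an arithmetic operation, a comparison, or the evaluation of the integer part or of an elementary function.

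Let $\T=\R/\Z$. An {\it arc} of length $\d$ is the image in $\T$ of an interval $[t,t+\d)$. Denote by $U_m$ the subgroup of $\T$ of order $m$, that is, the kernel of $t\mapsto mt$, and write $m\cdot S=\{mt:t\in S\}$. For $S\subseteq\T$ put $S_v=S\cap(S+v)$. If $S$ is finite, then
\begin{equation}\label{f:count}
\sum_{v\in U_q}|S_v|=\sum_{x\in S}|S\cap(x+U_q)|\,.
\end{equation}
The Katz--Koester inclusion reads
\begin{equation}\label{f:KK}
S_v+X\subseteq(S+X)_v\,.
\end{equation}

Put $Q=\lceil L^{1000}\rceil$ and $W=L^{13}$, and define the integer $u=O(\ell)$ by
\[
\frac{Q}{L\log Q}\le2^u<\frac{2Q}{L\log Q}\,.
\]
By the prime number theorem, the interval $(4Q,8Q]$ contains pairwise disjoint sets of primes $\mathcal Q_i$, $1\le i\le L$, each of size $2^u$. We call them {\it pools}, and label the elements of each pool by $\{0,1\}^u$.

We need the weak designs of \cite{RRV}.

\begin{lemma}\label{l:design}
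One can find, in $\exp(O(\ell^2))$ operations, sets $J_i\subseteq\{1,\dots,u\}^2$, $1\le i\le L$, of size $u$ such that $\sum_{j<i}2^{|J_i\cap J_j|}\le3i$ for all $i$.
\end{lemma}
\begin{proof}
Choose the $J_i$ successively among the graphs of maps from $\{1,\dots,u\}$ to itself. For a random map the mean of each summand is $(1+1/u)^u<3$. So a suitable map exists, and one can try all $u^u$ of them.
\end{proof}

Let $y$ range over the assignments of bits to $\{1,\dots,u\}^2$. Denote by $q_i(y)$ the prime of $\mathcal Q_i$ labelled by $y|_{J_i}$. For $1\le r\le L$ put $\Pi_r(y)=q_1(y)\cdots q_r(y)$. Then
\begin{equation}\label{f:Pi}
4Q^r\le\Pi_r(y)\le(8Q)^r\,.
\end{equation}

Finally, a set $A\subseteq\Gr$ is {\it $(c,a,m)$-spread} if every arc of length $Q^{-a}$ contains the point $cx/N$ for at most $m$ elements $x\in A$. Here $c\in\Gr$, $a$ is a nonnegative integer and $m\ge1$ is real.

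\section{The proof of the main result}

Theorem \ref{t:main} is a consequence of the following statement. It gives a short list of partitions of $\Gr$ into Bohr-type cells that nearly separates any set of a prescribed size.

\begin{theorem}\label{t:hash}
Let $1\le n\le N$. One can compute, in $\exp(O(\ell^4))$ operations, positive integers $R=O(\ell)$ and $B_1,\dots,B_R$ with $B_1\cdots B_R\le n\exp(O(\ell^2))$, and a multiset $\mathcal C\subseteq\Gr^R$ of size $\exp(O(\ell^4))$, with the following property. For $c\in\mathcal C$ and $\tau\in\R^R$ put
\[
h_{c,\tau}(x)=\big(\lfloor B_i(c_ix/N+\tau_i)\rfloor\bmod B_i\big)_{i=1}^R\,.
\]
Then for every $\tau$ and every $A\subseteq\Gr$ with $|A|\le n$ one has
\begin{equation}\label{f:hash}
\E_c|h_{c,\tau}(A)|\ge(1-L^{-7})|A|\,.
\end{equation}
\end{theorem}

We begin with two bounds for popular differences. In both, $q$ runs over one pool, and $S\subseteq\T$ is a finite nonempty set covered by $s$ arcs of length $\d\ge N^{-2}$.

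\begin{lemma}\label{l:Parseval}
If $s\d\le1/Q$, then some $x\in S$ satisfies $\P_q(|S\cap(x+U_q)|>W)\le L^{-10}$.
\end{lemma}
\begin{proof}
By \eqref{f:count} and Markov's inequality, it is enough to show that $\E_q\sum_{v\in U_q}|S_v|\le L^3|S|$. For $X\subseteq S$ put
\[
F_X(t)=\frac1{\d|S|}\,\big|\{x\in X:\ t\in x+[0,\d)\}\big|\,,
\]
and let $g=\sqrt{F_S}$, so that $\|g\|_2=1$. Both $F_S(t)$ and $F_S(t-v)$ are at least $F_{S_v}(t)$; this is \eqref{f:KK} with multiplicities. Hence $|S_v|/|S|\le\int_\T g(t)g(t-v)\,dt$, and Parseval's identity gives
\begin{equation}\label{f:energy}
\frac1{|S|}\sum_{v\in U_q}|S_v|\le q\sum_{j\in q\Z}|\FF g(j)|^2\,,
\end{equation}
where $\FF g(j)=\int_\T g(t)e(-jt)\,dt$.

The support of $g$ has measure at most $2s\d$, so $|\FF g(0)|^2\le2/Q$. Next, for $z>0$,
\[
\sum_j|\FF g(j)|^2|e(jz)-1|^2=\|g(\cdot+z)-g\|_2^2\le\|F_S(\cdot+z)-F_S\|_1\le2z/\d\,.
\]
Average this over $z\in[0,N^{-3}]$. For $|j|\ge N^3$ the mean of $|e(jz)-1|^2$ is at least $2-1/\pi$, and therefore $\sum_{|j|\ge N^3}|\FF g(j)|^2\le1/N\le1/Q$.

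Finally, an integer $j$ with $0<|j|<N^3$ is divisible by at most $3L/\log Q$ primes of the pool, that is, by a proportion at most $3L^2/Q$ of them. So the mean of \eqref{f:energy} does not exceed $8Q\,(3/Q+3L^2/Q)\le L^3$.
\end{proof}

For much sparser sets the factor $W$ can be removed by iterating the differences.

\begin{lemma}\label{l:walk}
If $\d\le(sQ)^{-5}$, then some $x\in S$ satisfies $\P_q(|S\cap(x+U_q)|>1)\le L^{-10}$.
\end{lemma}
\begin{proof}
Put $w=\lfloor2\log s/\log Q\rfloor+1$. Then $s^2<Q^w\le s^2Q$, and $w\le L$ because $s\le N$. Suppose that the lemma fails, and put $D=\lceil L\sqrt Q\rceil\le L^{-10}2^u$. From each point of $S$ one can then move to another point of $S$ by a nonzero element of $U_q$, for at least $D$ primes $q$.

Starting at a fixed point, make $w$ such moves with distinct primes. At least $D(D-1)\cdots(D-w+1)$ sequences of primes occur. Hence the number of sets of primes that occur is at least
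\[
\binom Dw\ge(D/w)^w\ge Q^{w/2}>s\,.
\]
The subgroups $U_q$ form a direct sum. So the endpoints of two walks with different sets of primes differ by a nonzero element of some $U_m$ with
\[
m\le(8Q)^{2w}\le Q^{5w/2}<(sQ)^5\le1/\d\,.
\]
No two such endpoints lie in one arc of length $\d$, and this is a contradiction.
\end{proof}

Now we pass from one prime to the product $\Pi_r(y)$.

\begin{lemma}\label{l:NW}
Let $1\le r\le L$, and let a finite set $S\subseteq\T$ be covered by $s$ arcs of length $\d\ge N^{-2}$. Suppose that one of the following holds:
\[
{\rm(i)}\ \ Q^{4r}\d\le(sQ)^{-5},\ \ K=1\,;\qquad\quad{\rm(ii)}\ \ Q^{4r}s\d\le1/Q,\ \ K=W\,.
\]
Then there are sets $S(y)\subseteq S$ such that $\P_y(x\notin S(y))\le L^{-9}$ for each $x\in S$, and every coset of $U_{\Pi_r(y)}$ contains at most $K^r$ points of $S(y)$.
\end{lemma}
\begin{proof}
Fix $i\le r$ and the bits of $y$ outside $J_i$. As the remaining bits vary, $q_i(y)$ is uniformly distributed in $\mathcal Q_i$, while $q_j(y)$ takes $2^{|J_i\cap J_j|}$ values. Let $\tilde p_i$ be the product of all these values over all $j<i$. It depends only on $i$ and the fixed bits, and it is not divisible by any prime of $\mathcal Q_i$. By Lemma \ref{l:design}, $\tilde p_i\le(8Q)^{3r}\le Q^{4r}$.

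The set $\tilde p_i\cdot S$ is covered by $s$ arcs of length $\tilde p_i\d$. So Lemma \ref{l:walk} in case (i), or Lemma \ref{l:Parseval} in case (ii), applies to all its nonempty subsets. Removing one point at a time, we order this set as $z_1,z_2,\dots$ so that for every $j$
\[
\P_{q\in\mathcal Q_i}\big(|\{z_j,z_{j+1},\dots\}\cap(z_j+U_q)|>K\big)\le L^{-10}\,.
\]
Call $z_j$ {\it $q$-good} if this intersection has at most $K$ elements. A coset of $U_q$ contains at most $K$ such points, as one sees by looking at the first of them. Let $S(y)$ consist of those $x\in S$ for which $\tilde p_ix$ is $q_i(y)$-good for all $i\le r$. Then $\P_y(x\notin S(y))\le rL^{-10}\le L^{-9}$.

Now fix $y$ and put $p_0=1$, $p_i=q_1(y)\cdots q_i(y)$. We have $p_{i-1}\mid\tilde p_i$ and $\gcd(p_i,\tilde p_i)=p_{i-1}$. Let $x\in S(y)$ and suppose that $p_ix$ is known. Then $q_i(y)\tilde p_ix$ is known as well, so there are at most $K$ possibilities for $\tilde p_ix$. The two points $p_ix$ and $\tilde p_ix$ determine $p_{i-1}x$. Descending from $i=r$ to $i=1$, we see that $p_rx$ leaves at most $K^r$ possibilities for $x$.
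\end{proof}

The last step is \eqref{f:KK} once more: a difference $v\in U_{q_i}$ of the set $S+U_{p_{i-1}}$ persists in the larger sumset $S+U_{\tilde p_i}$, and the latter does not depend on $q_i$.

\begin{lemma}\label{l:step}
Let $1\le r\le a$, $Q^a\le N^2$, and let $A\subseteq\Gr$ be a $(c,a,m)$-spread set with $|A|\le Q^b$, where $b\ge0$ is an integer. Suppose that one of the following holds:
\[
{\rm(i)}\ \ m=1,\ \ a\ge4r+5b+5,\ \ m'=1\,;\qquad{\rm(ii)}\ \ Q^am\ge Q^{b+6r+2},\ \ m'=Q^{r/50}m\,.
\]
Then there are $(c\,\Pi_r(y),a-r,m')$-spread sets $A(y)\subseteq A$ with $\P_y(x\notin A(y))\le4L^{-9}$ for each $x\in A$.
\end{lemma}
\begin{proof}
Note that $r\le a\le L$. Put $\d=Q^{-a}$ and $\theta_x=cx/N$. Take an integer $\Lambda$ divisible by $4NQ^a$ and by all primes of the pools, and let $I=U_\Lambda\cap[0,\d)$.

In case (i) put $A'=A$. In case (ii) cut $\T$ into $Q^a$ arcs of length $\d$, call an arc {\it heavy} if it contains $\theta_x$ for more than $m(8Q)^{-r}$ elements $x\in A$, and let $A'$ be the set of $x\in A$ with $\theta_x$ in a heavy arc. Consider
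\[
S=\bigcup_{x\in A'}(\theta_x+I)\,.
\]
This set is covered by $s$ arcs of length $\d$, where $s=Q^b$ in case (i) and $s\le2Q^b(8Q)^r/m$ in case (ii). The corresponding case of Lemma \ref{l:NW} applies. Indeed, this is immediate for (i), and for (ii) we have $Q^{4r}s\d\le2\cdot8^rQ^{-r-2}\le1/Q$.

Let $A(y)$ consist of $A\setminus A'$ and of those $x\in A'$ for which at least $\frac34|I|$ points of $\theta_x+I$ lie in $S(y)$. The probability bound follows from Markov's inequality.

Put $\Pi=\Pi_r(y)$ and take an arc $\Gamma$ of length $Q^{r-a}$. By \eqref{f:Pi}, its preimage under $t\mapsto\Pi t$ is $\Gamma'+U_\Pi$, where $\Gamma'$ is an arc of length at most $\d/4$. All sets $\theta_x+I$ with $\Pi\theta_x\in\Gamma$ therefore lie in $(\Gamma''\cap U_\Lambda)+U_\Pi$, for a single arc $\Gamma''$ of length $5\d/4$. This is a union of at most $\frac54|I|$ cosets of $U_\Pi$, so it contains at most $\frac54K^r|I|$ points of $S(y)$. Each point belongs to at most $m$ of the sets $\theta_x+I$. Hence
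\[
|\{x\in A(y)\cap A':\ \Pi\theta_x\in\Gamma\}|\le\tfrac53K^rm\,.
\]

In case (i) the left-hand side is an integer less than $2$, and we are done. In case (ii) the set $\Gamma'+U_\Pi$ meets at most $2\Pi$ arcs of our partition, so $A\setminus A'$ contributes at most $2\Pi m(8Q)^{-r}\le2m$ further elements. The total is at most $4W^rm\le Q^{r/50}m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hash}]
We first describe one {\it round}, for sets $A$ with $|A|\le Q^b$, where $0\le b\le L$. It consists of repeated applications of Lemma \ref{l:step}, each with a new independent $y$. The numerical parameters will depend only on $N$ and $b$. Let $a$ be the least integer with $Q^a\ge N$. Then $A$ is $(1,a,1)$-spread, and we start from here.

As long as $a\ge5b+9$, apply case (i) with $r=\lfloor(a-5b-5)/4\rfloor$. Each step multiplies $a-5b-8$ by at most $3/4$. So after $O(\ell)$ steps we have $a\le5b+8$, and still $m=1$. If $b\le2$, the round ends here, and we put $b'=0$.

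Suppose that $b\ge3$. The quantity $d=a+\log_Qm-b$ is now at most $4b+8$. As long as $d\ge8$, apply case (ii) with $r=\lfloor(d-2)/6\rfloor$. Such a step increases $\log_Qm$ by $r/50$ and decreases $d$ by $49r/50$, leaving $d\ge2$. Thus at all times
\[
\log_Qm\le(4b+8)/49\le b/10+1\le b\,.
\]
In particular $a\ge d\ge r$, as the lemma requires. Since $r\ge(d-2)/12$, there are $O(\ell)$ steps. At the end $d<8$, and we put $b'=\lceil\log_Qm\rceil\le b/10+2$.

In both cases the round gives integers $a$ and $b'$ with
\begin{equation}\label{f:round}
a+b'\le b+18\,,\qquad b'\le4b/5\,,
\end{equation}
and a multiset of $2^{O(\ell u^2)}=\exp(O(\ell^3))$ multipliers $c$, none of which depends on $A$. For a random $c$ we have obtained a $(c,a,Q^{b'})$-spread subset of $A$ that misses any given element with probability at most $O(\ell)\cdot4L^{-9}\le L^{-8}$.

Now put $b_0=\lceil\log_Qn\rceil$ and run the $i$th round with $b=b_{i-1}$. Denote its output by $a_i$, $b_i$, $\mathcal C_i$. We stop after the first round $R$ for which $b_R=0$. By \eqref{f:round}, $R=O(\ell)$ and $\sum_ia_i\le b_0+18R$. So $B_i=Q^{a_i}$ and $\mathcal C=\mathcal C_1\times\dots\times\mathcal C_R$ have the required sizes, and they can be listed in the stated time.

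Let $|A|\le n$. Suppose that after $i-1$ rounds we have a subset of $A$ on which the first $i-1$ coordinates of $h_{c,\tau}$ have fibres of size at most $Q^{b_{i-1}}$. Apply the $i$th round to each fibre. Fixing the $i$th coordinate confines $c_ix/N$ to an arc of length $Q^{-a_i}$, so the new fibres have size at most $Q^{b_i}$. In the end $h_{c,\tau}$ is injective on the remaining set, and each element of $A$ has been lost with probability at most $RL^{-8}\le L^{-7}$.
\end{proof}

It remains to connect these partitions with Fourier coefficients. Apply Theorem \ref{t:hash} with $n=\min\{4k,N\}$. Put $V=\lceil L^8\rceil$, $\mathcal B=\prod_i\Z/B_i\Z$ and $B=|\mathcal B|$. The elements of $\mathcal B$ are called {\it buckets}. A {\it seed} is a pair $\o=(c,\tau)$ with $c\in\mathcal C$ and $\tau_i\in\{j/(VB_i):0\le j<V\}$. There are $\exp(O(\ell^4))$ seeds.

Let $\gamma=(\gamma_1,\dots,\gamma_R)$ have independent centred normal coordinates with standard deviations $\kappa_i=(LVB_i)^{-1}$. Define
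\[
T_\o(x,\beta)=\P_\gamma\big(h_{c,\tau+\gamma}(x)=\beta\big)\,,\qquad T_\o g(\beta)=\sum_xT_\o(x,\beta)g(x)\,,
\]
and $\lambda_\o(x)=1-T_\o(x,h_\o(x))$. The event $|B_i\gamma_i|\ge1/V$ has probability at most $2e^{-L^2/2}$. Also, for at most two values of $\tau_i$ the number $B_i(c_ix/N+\tau_i)$ is at distance less than $1/V$ from an integer. Hence for every $x$
\begin{equation}\label{f:leak}
\E_\o\lambda_\o(x)\le R\,(2/V+2e^{-L^2/2})\le L^{-7}\,.
\end{equation}
Our set of frequencies is
\[
\Omega=\bigcup_{c\in\mathcal C}(\Omega_c+\mathcal T)\,,\qquad\Omega_c=\Big\{\sum_ij_ic_i:\ j_i\in\Z,\ |j_i|\le L^2VB_i\Big\}\,,
\]
where $\mathcal T$ consists of $0$ and the powers $1,2,4,\dots$ not exceeding $N$. It has at most $k\exp(O(\ell^4))$ elements and can be listed in as many operations.

\begin{lemma}\label{l:compute}
Each of the following takes $k\exp(O(\ell^2))$ operations.

{\rm(a)} Given $\FF f$ on $\Omega_c$ with errors at most $\eta$, one can compute $T_\o f$, as a linear function of the data, with $\ell_1$-error at most $N^{-200}\|f\|_1+\exp(O(\ell^2))\sqrt k\,\eta$.

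{\rm(b)} Given a $k$-sparse function $g$, one can compute $T_\o g$ with $\ell_1$-error at most $N^{-200}\|g\|_1$.
\end{lemma}
\begin{proof}
(a) Let $\psi_i(t)$ be the probability that $t+\gamma_i$ falls into the arc $[0,1/B_i)$. Then $T_\o(x,\beta)=\prod_i\psi_i(c_ix/N+\tau_i-\beta_i/B_i)$ and
\[
\FF\psi_i(j)=e^{-2\pi^2\kappa_i^2j^2}\int_0^{1/B_i}e(-jt)\,dt\,.
\]
Consequently,
\[
T_\o f(\beta)=\sum_{j\in\Z^R}\FF f\Big(-\sum_ij_ic_i\Big)\prod_i\FF\psi_i(j_i)\,e(j_i\tau_i-j_i\beta_i/B_i)\,.
\]
We have $\sum_j|\FF\psi_i(j)|\le2LV$, and the part of this sum with $|j|>L/\kappa_i=L^2VB_i$ is at most $2LVe^{-L^2}$. So discarding the terms in which some $|j_i|>L^2VB_i$ costs, in $\ell_1$, at most
\[
BR(2LV)^Re^{-L^2}\|f\|_1\le N^{-200}\|f\|_1\,.
\]

Group the remaining terms by the residues $j_i\bmod B_i$. Each of the $B$ groups has at most $H=(3L^2V)^R=\exp(O(\ell^2))$ terms, and one fast Fourier transform on $\mathcal B$ completes the computation. The errors in the data change the sum of each group by at most $H\eta/B$. By Parseval's identity they change the result by at most $H\eta$ in $\ell_2$, hence by at most $\sqrt BH\eta$ in $\ell_1$.

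(b) Outside an event of probability $2Re^{-L^2/2}$, the vector $\gamma$ changes each of the $R$ integer parts by at most one. So for each $x\in\supp g$ it suffices to consider $3^R$ outcomes. Their probabilities are expressed through the normal distribution function, which can be evaluated to accuracy $N^{-300}$ in $L^{O(1)}$ operations.
\end{proof}

Let $g:\Gr\to\C$. Order $\Gr$ so that $|g|$ does not increase, and cut it into consecutive blocks $X_0,X_1,\dots$ of $2k$ points; the last block may be shorter. Let $F_\o$ be the set of points of $X_0$ that come first in their fibre of $h_\o$. For $x\in F_\o$ put
\[
\nu_\o(x)=\lambda_\o(x)|g(x)|+\sum_{x'\ne x}T_\o(x',h_\o(x))|g(x')|\,.
\]
Then for any function $\chi$ of modulus one
\begin{equation}\label{f:noise}
|T_\o(g\chi)(h_\o(x))-g(x)\chi(x)|\le\nu_\o(x)\,.
\end{equation}
The next lemma is a version of an argument from \cite{BGIKS}.

\begin{lemma}\label{l:Z}
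The quantity $Z_\o=\sum_{x\in X_0\setminus F_\o}|g(x)|+\sum_{x\in F_\o}\nu_\o(x)$ satisfies $\E_\o Z_\o\le8L^{-7}\|g\|_1$.
\end{lemma}
\begin{proof}
Let $Y=\{x\notin F_\o:\ h_\o(x)\in h_\o(X_0)\}$. The points of $F_\o$ have distinct buckets. A point $x'\notin Y$ sends mass at most $\lambda_\o(x')$ to the buckets $h_\o(x)$ with $x\in F_\o\setminus\{x'\}$. Therefore
\[
Z_\o\le2\sum_{x\in Y}|g(x)|+2\sum_{x\in\Gr}\lambda_\o(x)|g(x)|\,.
\]
By \eqref{f:leak}, the last sum has mean at most $L^{-7}\|g\|_1$.

If $A$ is an initial segment of $X_0$, then $|A\cap Y|=|A|-|h_\o(A)|$, which has mean at most $L^{-7}|A|$ by \eqref{f:hash}. On $X_0$ the function $|g|$ is a nonnegative combination of indicators of initial segments. Hence $\E_\o\sum_{x\in X_0\cap Y}|g(x)|\le L^{-7}\|g\|_1$.

For $j\ge1$ we have $|X_j\cap Y|\le|X_0\cup X_j|-|h_\o(X_0\cup X_j)|$, which has mean at most $4kL^{-7}$. On $X_j$ one has $|g|\le(2k)^{-1}\sum_{x\in X_{j-1}}|g(x)|$. So these blocks together contribute at most $2L^{-7}\|g\|_1$ to the mean of $\sum_{x\in Y}|g(x)|$. Adding the bounds gives the lemma.
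\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $g=f$. By \eqref{f:noise},
\[
\sum_{x\in X}|f(x)|\le\sum_{x\in X_0}|f(x)|\le Z_\o+\|T_\o f\|_1\,.
\]
Apply Lemma \ref{l:compute}(a) to the zero data, with $\eta=\max_{\xi\in\Omega}|\FF f(\xi)|$. It gives $\|T_\o f\|_1\le N^{-200}\|f\|_1+\mathcal E\sqrt k\,\eta$. Averaging over $\o$ and using Lemma \ref{l:Z}, we arrive at \eqref{f:main}.
\end{proof}

\begin{remark}\label{r:tight}
If $|\Omega|<k$, then some nonzero $k$-sparse function has $\FF f|_\Omega=0$. So at least $k$ frequencies are needed in both theorems. If $f$ takes random signs on $k$ points, then typically $\|\FF f\|_\infty=O(\sqrt{k\log N})$. So the power $\sqrt k$ in \eqref{f:main} and \eqref{f:alg} cannot be lowered either.
\end{remark}

\begin{remark}
It is stability that makes the problem difficult. An interval of $2k$ frequencies already determines a $k$-sparse function. However, for the function with $f(0)=1$, $f(1)=-1$ and no other nonzero values, one has $|\FF f(\xi)|=O(k/N)$ for all $|\xi|\le k$.
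\end{remark}

\section{Further results}

Inequality \eqref{f:main} shows that a nonzero function with $\FF f|_\Omega=0$ has less than half of its $\ell_1$-norm on any $k$ points. By the triangle inequality, every $k$-sparse function is then the unique $\ell_1$-minimizer among the functions with the same Fourier coefficients on $\Omega$. We now show that recovery can also be done in almost linear time.

\begin{proof}[Proof of Theorem \ref{t:alg}]
We start with $f_*=0$ and repeatedly improve the $k$-sparse approximation $f_*$. Let $g=f-f_*$ be the current error, and note that $\sigma_{2k}(g)\le\sigma_k(f)$.

Put $\chi_t(x)=e(-tx/N)$, so that $\FF{f\chi_t}(\xi)=\FF f(\xi+t)$. Fix a seed $\o$. Applying Lemma \ref{l:compute} to $f\chi_t$ and $f_*\chi_t$, we compute approximations $z_t$ to $T_\o(g\chi_t)$ for all $t\in\mathcal T$. Their errors $\varepsilon(\beta)=\sum_{t\in\mathcal T}|z_t(\beta)-T_\o(g\chi_t)(\beta)|$ satisfy
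\[
\sum_\beta\varepsilon(\beta)\le\eta_*:=N^{-199}(\|f\|_1+\|g\|_1)+\exp(O(\ell^2))\sqrt k\,\eta\,.
\]

For each bucket $\beta$ with $z_0(\beta)\ne0$ we look for $x\in\Gr$ such that
\begin{equation}\label{f:locate}
|z_t(\beta)-z_0(\beta)\chi_t(x)|\le|z_0(\beta)|/4\qquad\mbox{for all }t\in\mathcal T\,.
\end{equation}
For $t\neq0$ this condition confines $tx/N$ to a known arc of length $1/12$. So it confines $x/N$ to one of $t$ equally spaced arcs of length $1/(12t)$. For $t\ge2$ at most one of them meets the arc found for $t/2$. The last arc is shorter than $1/N$. Thus \eqref{f:locate} has at most one solution, and $O(L)$ operations find it or show that there is none. If $x$ is a solution, the bucket {\it outputs} the function equal to $z_0(\beta)$ at $x$ and to zero elsewhere. Let $g_\o$ be the sum of all outputs.

We claim that
\begin{equation}\label{f:one_seed}
\|g-g_\o\|_1\le2\sigma_k(f)+21Z_\o+19\eta_*\,.
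\end{equation}
Let $x\in F_\o$, $\beta=h_\o(x)$ and $\mu=\nu_\o(x)+\varepsilon(\beta)$. By \eqref{f:noise}, $|z_t(\beta)-g(x)\chi_t(x)|\le\mu$ for all $t\in\mathcal T$. If $|g(x)|>9\mu$, then $x$ solves \eqref{f:locate}, and the value $g(x)$ is recovered with error at most $\mu$. Otherwise $|g(x)|+|z_0(\beta)|\le19\mu$. So the point $x$ and its bucket contribute at most $19\mu$ to $\|g-g_\o\|_1$.

The points outside $F_\o$ contribute at most $\sigma_{2k}(g)+Z_\o$. The buckets outside $h_\o(F_\o)$ contribute at most the sum of their errors $\varepsilon(\beta)$ plus
\[
\sum_{x\notin F_\o}|g(x)|+\sum_{x\in F_\o}\lambda_\o(x)|g(x)|\le\sigma_{2k}(g)+Z_\o\,.
\]
This proves \eqref{f:one_seed}.

By Lemma \ref{l:Z} and Markov's inequality, at least two thirds of the seeds satisfy
\begin{equation}\label{f:good}
\|g-g_\o\|_1\le\Delta:=2\sigma_k(f)+504L^{-7}\|g\|_1+19\eta_*\,.
\end{equation}
For each seed $\o'$ compute the radius of the smallest $\ell_1$-ball about $g_{\o'}$ that contains $g_\o$ for at least half of the seeds $\o$. Choose a seed $\o_0$ for which this radius is least. It is at most $2\Delta$, and the ball contains some $g_\o$ satisfying \eqref{f:good}. Hence $\|g-g_{\o_0}\|_1\le3\Delta$.

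The function $p=f_*+g_{\o_0}$ therefore satisfies $\|f-p\|_1\le3\Delta$ and $\sigma_k(p)\le\sigma_k(f)+3\Delta$. We obtain the new $f_*$ by keeping the $k$ values of $p$ of largest modulus. Its error is at most
\[
\sigma_k(f)+6\Delta\le13\sigma_k(f)+L^{-6}\|g\|_1+N^{-150}\|f\|_1+\exp(O(\ell^2))\sqrt k\,\eta\,.
\]
After $\lceil L\rceil$ repetitions this gives \eqref{f:alg}.

Each $g_\o$ is $B$-sparse, and there are $\exp(O(\ell^4))$ pairs of seeds. So the whole algorithm makes $k\exp(O(\ell^4))$ operations, and it reads $\FF f$ only on $\Omega$.
\end{proof}

\begin{remark}
The factor $\mathcal E$ comes from the number of multipliers. There are $O(\ell)$ rounds of $O(\ell)$ steps, and each step uses $u^2=O(\ell^2)$ bits. The number of samples per seed is only $k\exp(O(\ell^2))$. Whether $\mathcal E$ can be replaced by a power of $\log N$ remains open.
\end{remark}

\end{document}
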